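\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mb}{\overline{M}}
\newcommand{\sM}{\overline{\mathscr M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
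\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Shafarevich finiteness without a discriminant]{The Miyaoka--Yau inequality and Shafarevich finiteness without a fixed discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We apply the orbifold Miyaoka--Yau inequality to threefolds fibred in stable curves and obtain an Arakelov inequality whose constants do not depend on the degeneracy locus. We also prove that generically smooth families of stable curves of variation at least two are rigid, even when the degeneracy locus is allowed to move. Combined with the height inequality of McQuillan and Yamanoi, this yields a form of the geometric Shafarevich conjecture in which no discriminant is prescribed. In particular, a normal projective variety of dimension at least two and Picard number one carries only finitely many non-isotrivial, generically smooth families of stable curves of a given genus.
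\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1962 Shafarevich conjectured that a complex curve carries only finitely many non-isotrivial families of curves of genus $g\ge 2$ that are smooth outside a prescribed finite set. This was proved by Parshin \cite{Par68} and Arakelov \cite{Ara71}. The boundedness half of the statement can be derived from the Miyaoka--Yau inequality \cite{Yau77,Miy84}, which Vojta \cite{Voj88} used to show that
\begin{equation}\label{eq:vojta}
\omega_{X/B}^2\le (2g-2)\,(2g(B)-2+s)
\end{equation}
for a non-isotrivial family of stable curves $X\to B$ with $s<\infty$ singular fibres.

Over a curve the number $s$ cannot be left free. Indeed, there are non-isotrivial families over $\PP^1$, and they can be pulled back by arbitrary maps $B\to\PP^1$. The extensions of the Shafarevich conjecture to higher dimensional bases accordingly begin by fixing a discriminant, or at least its degree. The purpose of this paper is to show that this hypothesis can often be dropped once the family varies in two directions.

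We work over $\CC$ and fix integers $g,n\ge0$ with
$$\chi:=2g-2+n>0 .$$
By a \emph{stable family} over a variety $B$ we mean a family of stable $n$-pointed curves of genus $g$, defined over all of $B$, whose general fibre is smooth. Its \emph{variation} is the dimension of the image of the moduli map $B\to\Mb_{g,n}$. No assumption is made on the position, the degree, the singularities or the multiplicities of the discriminant. Families are always counted up to isomorphism over $B$.

\begin{bigthm}[Finiteness without a discriminant]\label{thm:A}
Let $B$ be a normal projective variety of dimension at least two.
\begin{enumerate}
\item[$(i)$] If $B$ has Picard number one, there are only finitely many non-isotrivial stable families over $B$.
\item[$(ii)$] If $B$ is a Mori dream space, for instance a Fano manifold, there are only finitely many stable families over $B$ of variation at least two.
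\end{enumerate}
\end{bigthm}

Some condition on $B$ is needed, since there is a K3 surface with infinitely many stable families of variation two (Example~\ref{ex:K3}). The statement that holds for every $B$ involves the nef cone. A stable family has a class $\kappa\in N^1(B)_{\R}$, the pull-back of the ample class $\kappa_1$ of $\Mb_{g,n}$. It is nef, and its numerical dimension $\nu(\kappa)$ is the variation of the family. We call a cone $\Pi\subset N^1(B)_\R$ \emph{admissible} if
$$\Pi=\Pi_0+\R_{\ge0}F_1+\dots+\R_{\ge0}F_r ,$$
where $\Pi_0$ is a closed convex cone of nef classes whose non-zero elements satisfy $\nu\ge2$, and $F_1,\dots,F_r$ are semiample divisors with $\nu(F_j)=1$. The cone spanned by any finite set of semiample divisors is admissible.

\begin{bigthm}[Finiteness over an arbitrary base]\label{thm:B}
Let $B$ be a normal projective variety and let $\Pi\subset N^1(B)_\R$ be an admissible cone. Then there are only finitely many stable families over $B$ of variation at least two with $\kappa\in\Pi$.
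\end{bigthm}

\subsection*{A few remarks about Theorem~\ref{thm:B}}

$(a)$ The theorem bounds the discriminant rather than assuming it. As $\kappa$ ranges over $\Pi$, only finitely many divisors of $B$ occur as discriminants.

$(b)$ It can be read as a de Franchis theorem for the proper stack $\sM_{g,n}$. This stack is far from hyperbolic, and for small $g$ and $n$ it is even unirational.

$(c)$ The result concerns nodal curves only. It fails in variation one, it fails if the general fibre is singular, and its analogue for families of canonical surfaces is false. See \S\ref{ss:assumptions}.

\medskip

As in the classical case, the proof divides into boundedness and rigidity. The main source of boundedness is the following inequality. Here $\omega$ denotes the relative log canonical class of the family and $\delta$ its discriminant, counted with multiplicities.

\begin{bigthm}[An Arakelov inequality without a discriminant]\label{thm:C}
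Let $S$ be a smooth projective surface. Let $A$ be either zero or a very ample divisor, and assume that $N:=K_S+A$ is nef. Then every stable family over $S$ satisfies
\begin{equation}\label{eq:main}
\frac{3\,\kappa^2}{\chi(\chi+2)}\ \le\ 3\,\omega^3\ \le\ (8\delta-\kappa)\cdot N+\chi\bigl(8c_2(S)+8N\cdot A-N^2\bigr).
\end{equation}
Consequently, given an ample divisor $H$ on $S$, there is a constant $C=C(S,H,g,n)$ such that every stable family over $S$ satisfies
\begin{equation}\label{eq:linear}
\kappa^2\le C\,(\kappa\cdot H+1).
\end{equation}
\end{bigthm}

The discriminant appears in \eqref{eq:main} just as it does in \eqref{eq:vojta}. The difference is that the left hand side is now quadratic in the moduli map while the right hand side is linear, so that the term in $\delta$ can be absorbed. The geometric reason is that the relative cotangent sheaf has its second Chern class supported on the nodes of the fibres, and $\omega$ is numerically trivial there.

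\begin{bigthm}[Rigidity with a moving discriminant]\label{thm:D}
Let $B$ be a smooth projective variety and $T$ a smooth connected curve. Consider a stable family over $B\times T$ whose restriction to some slice $B\times\{t_0\}$ is a stable family of variation at least two. Then the moduli map $B\times\{t\}\to\Mb_{g,n}$ does not depend on $t\in T$.
\end{bigthm}

By Theorems~\ref{thm:C} and~\ref{thm:D}, the classes $\kappa$ of an infinite sequence of families have to escape towards a nef ray of numerical dimension one. In an admissible cone such a ray comes from a fibration over a curve. The last step of the proof shows that the horizontal components of the discriminants would then violate Vojta's $1+\ep$ height inequality, which is a theorem of McQuillan and Yamanoi.

\subsection*{Application to K3 surfaces and homogeneous varieties}

\begin{coro}\label{cor:app}
\leavevmode
\begin{enumerate}
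\item[$(i)$] Every stable family over a projective K3 surface $S$ satisfies $\kappa^2\le64\chi^2(\chi+2)$. The stable families of variation two over $S$ form finitely many orbits under $\Aut(S)$.
\item[$(ii)$] A stable family over a homogeneous projective variety, such as an abelian variety, has variation at most one. In particular, stable families over $\PP^d$ are isotrivial for $d\ge2$.
\end{enumerate}
\end{coro}

The bound in $(i)$ is the same for all K3 surfaces. The statement about $\PP^d$ is elementary and may well be known to experts.

\subsection*{Structure of the paper}
\leavevmode

$\bullet$ Section~\ref{sec:prelim} collects the facts about stable families that we use and states the results quoted from the literature.

$\bullet$ Section~\ref{sec:MY} computes the orbifold Chern classes of the total space of a stable family over a surface and proves Theorem~\ref{thm:C}.

$\bullet$ Section~\ref{sec:rigid} shows that the components of the discriminant are negative curves in a suitable sense, and deduces Theorem~\ref{thm:D}.

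$\bullet$ Section~\ref{sec:finite} contains the proofs of Theorems~\ref{thm:A} and~\ref{thm:B} and of Corollary~\ref{cor:app}, followed by examples.

\subsection*{Previously known results}
As far as we know, earlier boundedness and finiteness theorems all involve the discriminant in their hypotheses or in their constants.

$\cdot$ The theorem of Parshin and Arakelov was proved for pointed curves by Imayoshi and Shiga \cite{IS88}. Caporaso \cite{Cap02} bounded the number of families in terms of the two genera and the number of singular fibres. Kov\'acs and Lieblich \cite{KL10} proved boundedness for families of canonically polarized manifolds over a fixed quasi-projective base of any dimension.

$\cdot$ Arakelov inequalities over higher dimensional bases were obtained by Lu, Tan and Zuo \cite{LTZ17} and by Kov\'acs and Taji \cite{KT24}. Their upper bounds are expressed through the log canonical class of the base together with the discriminant.

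$\cdot$ Del Padrone and Mistretta \cite{DPM06} studied the varieties over which every \emph{smooth} family of curves is isotrivial.

$\cdot$ The idea of applying the Miyaoka--Yau inequality to the total space of a family is taken from \cite{Voj88}. The version of that inequality for singular pairs that we need is due to Guenancia and Taji \cite{GT22}. Bounding the degree of a morphism by comparing the growth of the two sides of a Chern class inequality is in the spirit of Amerik, Rovinsky and Van de Ven \cite{ARV99}.

\section{Preliminaries on stable families and tautological classes}\label{sec:prelim}

\subsection{Tautological classes}\label{ss:taut}
Let $f:X\to B$ be a stable family over a normal projective variety, with marked sections $\sigma_1,\dots,\sigma_n$. We put
$$\Sigma:=\textstyle\sum_i\sigma_i(B),\qquad \omega:=c_1\bigl(\omega_{X/B}(\Sigma)\bigr),\qquad \kappa:=f_*(\omega^2),\qquad \psi_i:=c_1(\sigma_i^*\omega_{X/B}).$$
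The class $\omega$ has degree $\chi$ on the fibres. The \emph{discriminant} $\delta$ is the pull-back of the boundary divisor of the stack $\sM_{g,n}$. It is an effective Cartier divisor on $B$. The following facts are standard, see \cite[Chapters X--XIV]{ACG11} and \cite{Cor93}.

\begin{enumerate}
\item[(F1)] The classes $\omega$ and $\psi_i$ are nef, and $\kappa$ is the pull-back of an ample $\Q$-divisor on $\Mb_{g,n}$. In particular there is a constant $c_0=c_0(g,n)\ge1$ such that
\begin{equation}\label{eq:c0}
c_0\kappa-\delta\ \text{ is nef for every stable family.}
\end{equation}

\item[(F2)] In the Kuranishi space of a stable pointed curve, the locus where a given node persists is a smooth hypersurface $\{t=0\}$. Its conormal bundle is canonically the tensor product of the cotangent lines to the two branches at the node. Near that node, $X$ is analytically isomorphic over $B$ to $\{xy=h\}$, where $h$ is the pull-back of $t$. The product of the functions $h$, taken over all nodes of the fibre, is a local equation of $\delta$.

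\item[(F3)] For every dual graph, the gluing morphism $\prod_v\sM_{g_v,n_v}\to\sM_{g,n}$ is finite and pulls $\kappa$ back to $\sum_v\kappa_v$. The numbers $\chi_v=2g_v-2+n_v$ are positive and add up to $\chi$.

\item[(F4)] The scheme $\Isom_B(X,X')$ of isomorphisms between two families of stable pointed curves is finite and unramified over $B$.
\end{enumerate}

\subsection{Consequences of the Hodge index theorem}
The argument in the next lemma is classical, cf.\ \cite{Ara71,Szp81}.

\begin{lemma}\label{lem:hodge}
Let $Y\to T$ be a stable family over a smooth projective curve.
\begin{enumerate}
\item[$(i)$] If $s$ is a section other than the marked ones, then $\deg\kappa\le\chi(\chi+2)\,\omega\cdot s$.
\item[$(ii)$] For every marked section, $\deg\kappa\le\chi^2\deg\psi_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The surface $Y$ has only singularities of type $A$, so its minimal resolution $Y'$ is crepant. Regard any section $s$ as a curve on $Y'$. The class $\chi s-\omega$ has degree zero on the general fibre, so the Hodge index theorem gives
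$$0\ge(\chi s-\omega)^2=\chi^2s^2-2\chi\,\omega\cdot s+\deg\kappa .$$
By adjunction, $s^2=-\omega\cdot s+\Sigma\cdot s$. If $s$ is not marked, then $\Sigma\cdot s\ge0$, and $(i)$ follows. If $s=\sigma_i$, then $\omega\cdot s=0$ and $s^2=-\deg\psi_i$, which gives $(ii)$.
\end{proof}

\begin{lemma}\label{lem:kappa2}
A stable family $f:X\to S$ over a smooth projective surface satisfies
$$\kappa^2\le\chi(\chi+2)\,\omega^3 .$$
\end{lemma}

\begin{proof}
Set $\Theta:=\chi(\chi+2)\,\omega-f^*\kappa$. Let $\Gamma\subset X$ be an irreducible curve that is not contained in $\Sigma\cup f^{-1}(\Supp\delta)$. The pull-back of the family to the normalization of $\Gamma$ has smooth general fibre, and it has a tautological section which is not marked. Lemma~\ref{lem:hodge}$(i)$ gives $\Theta\cdot\Gamma\ge0$.

If $L$ is an ample $\Q$-divisor on $X$, a positive multiple of $L^2$ is represented by a general complete intersection curve. Hence $\Theta\cdot L^2\ge0$. As $\omega$ is nef, we may let $L$ tend to $\omega$. We get $\Theta\cdot\omega^2\ge0$, and $\omega^2\cdot f^*\kappa=\kappa^2$ by the projection formula.
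\end{proof}

\subsection{Families with a given moduli map}

\begin{lemma}\label{lem:twists}
Let $B$ be a normal projective variety. Two stable families over $B$ that are isomorphic over a dense open subset are isomorphic. Only finitely many stable families over $B$ have a given moduli map.
\end{lemma}

\begin{proof}
By (F4), the closure of a rational section of $\Isom_B(X,X')$ is finite and birational over $B$. Since $B$ is normal, it is a section. This proves the first assertion.

Fix a stable family $X$. Let $U\subset B$ be a smooth dense open subset over which the automorphism groups of the fibres have constant order $k$. If $X'$ has the same moduli map as $X$, then $\Isom_U(X,X')$ is finite and unramified over $U$, and all its fibres have $k$ points. It is therefore \'etale, and it is a torsor under the finite \'etale group scheme $\Aut_U(X)$. This torsor determines $X'|_U$, hence $X'$. There are finitely many such torsors because $\pi_1(U)$ is finitely generated.
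\end{proof}

\subsection{Results quoted from the literature}
For a dlt pair $(X,D)$ with $D$ reduced, the class $c_2(X,D)$ is defined as follows. Outside a subset of codimension three, $(X,D)$ is locally the quotient of a log smooth pair by a finite group acting freely in codimension one. The logarithmic cotangent bundles of these charts form an orbifold vector bundle, and $c_2(X,D)$ is its second Chern class. See \cite[\S\S2--3]{GT22}.

\begin{theorem}[Miyaoka--Yau inequality, {\cite[Theorem B]{GT22}}]\label{thm:GT}
Let $(X,D)$ be a projective dlt pair of dimension three, where $D$ is reduced and has $\Q$-Cartier components. If $K_X+D$ is nef and not numerically trivial, then
$$3\,(K_X+D)^3\le 8\,c_2(X,D)\cdot(K_X+D).$$
\end{theorem}

\begin{theorem}[\cite{Par68,Ara71,IS88}]\label{thm:PA}
A smooth quasi-projective curve carries only finitely many non-isotrivial families of smooth $n$-pointed curves of genus $g$.
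\end{theorem}

\begin{theorem}[McQuillan, Yamanoi; {\cite[\S9]{Yam04}, \cite[Theorem 3.1]{Gas09}}]\label{thm:MY1eps}
Let $S$ be a smooth projective surface with a fibration onto a curve, and let $F$ be the class of a fibre. For every $\ep>0$ there is a constant $C_\ep>0$ such that every irreducible curve $D\subset S$ of geometric genus $\gamma$ with $F\cdot D>0$ satisfies
$$K_S\cdot D\le(1+\ep)(2\gamma-2)+C_\ep\,F\cdot D .$$
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Ols07}}]\label{thm:Olsson}
For a projective variety $B$, the stack $\Hom(B,\sM_{g,n})$ is a Deligne--Mumford stack, and its natural morphism to the scheme $\Hom(B,\Mb_{g,n})$ is of finite type.
\end{theorem}

\section{The Miyaoka--Yau inequality for the total space}\label{sec:MY}

\subsection{Setting}
Let $S$, $A$ and $N=K_S+A$ be as in Theorem~\ref{thm:C}, and let $f:X\to S$ be a stable family. Inequality \eqref{eq:main} depends only on the linear equivalence class of $A$. If $A\ne0$, we may therefore assume that $A$ is a smooth irreducible curve which meets $\Supp\delta$ transversally at smooth points. Put
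$$D:=\Sigma+f^*A .$$
The projective threefold $X$ is a local complete intersection and is smooth away from the nodes of the fibres. It is thus normal and Gorenstein, and
\begin{equation}\label{eq:KX}
K_X+D=\omega+f^*N .
\end{equation}
This class is nef and has degree $\chi>0$ on the fibres.

Let $Z_1,\dots,Z_q$ be the irreducible components of the locus of nodes of the fibres. By (F2) they are curves, finite over $S$. At a general point of $Z_j$ there are coordinates $(s,t)$ on $S$ in which $X$ has the equation $xy=t^{m_j}$, and
\begin{equation}\label{eq:delta}
\delta=\textstyle\sum_j m_j\,f_*Z_j .
\end{equation}

\subsection{Singularities and Chern classes}

\begin{lemma}\label{lem:dlt}
The pair $(X,D)$ is dlt, and the components of $D$ are Cartier.
\end{lemma}

\begin{proof}
The marked sections are disjoint and lie in the smooth locus of $f$. The divisor $f^*A$ is reduced and irreducible if $A\neq0$. So the components of $D$ are Cartier, and $(X,D)$ is log smooth wherever $f$ is smooth.

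Let $z$ be a node of a fibre, with local equation $xy=h$. If $X$ is smooth at $z$, then $dh\ne0$ at $f(z)$. If moreover $f(z)\in A$, then $h|_A$ is a coordinate by transversality, so $f^*A$ is smooth at $z$. Hence $(X,D)$ is log smooth outside the singular locus of $X$.

It remains to check that the divisors over $X$ centred in the singular locus have discrepancy $>-1$. Let $z$ be a singular point, and let $A'\subset S$ be a germ of smooth curve through $f(z)$ that is not contained in $\Supp\delta$. We take $A'=A$ if $f(z)\in A$. Near $z$, the Cartier divisor $f^*A'$ has the equation $xy=\tau^m$, where $\tau$ is a coordinate on $A'$. This is a Du Val singularity, so $(X,f^*A')$ is plt near $z$ by inversion of adjunction \cite[Theorem 5.50]{KM98}. Since $D\le f^*A'$ near $z$, the lemma follows.
\end{proof}

\begin{propo}\label{prop:c2}
With the notation above,
$$c_2(X,D)\equiv f^*c_2\bigl(\Omega^1_S(\log A)\bigr)+\omega\cdot f^*N+\sum_j\frac1{m_j}Z_j .$$
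\end{propo}

\begin{proof}
Removing finitely many points from $X$ does not change its Chow group of $1$-cycles. After doing so, we may assume that $D$ does not meet the curves $Z_j$, and that $X$ is given by $xy=t^{m_j}$ near every point of $Z_j$. At such a point the orbifold chart is $\CC^3$, with coordinates $(u,v,s)$ and
$$x=u^{m_j},\qquad y=v^{m_j},\qquad t=uv .$$
Let $\mathscr E$ be the orbifold logarithmic cotangent bundle of $(X,D)$. Let $\mathscr I$ be the orbifold ideal sheaf that equals $(u,v)$ on these charts and is trivial elsewhere. We claim that the natural sequence
\begin{equation}\label{eq:seq}
0\longrightarrow f^*\Omega^1_S(\log A)\longrightarrow\mathscr E\longrightarrow\mathscr I\otimes\omega_{X/S}(\Sigma)\longrightarrow0
\end{equation}
is exact. This is clear where $f$ is smooth. On the chart above, the pull-back of $\omega_{X/S}$ is generated by $\theta=du/u=-dv/v$, and the second map sends $du$, $dv$, $ds$ to $u\theta$, $-v\theta$, $0$. Its image is $(u,v)\theta$. Its kernel is freely generated by $ds$ and $v\,du+u\,dv=dt$. This proves the claim.

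The ideal $\mathscr I$ defines a smooth curve in each chart. Hence $c_1(\mathscr I)=0$, and $c_2(\mathscr I)$ is the orbifold class of this curve. Since the stabilizer along $Z_j$ has order $m_j$, that class is $\sum_jZ_j/m_j$. Tensoring a sheaf of rank one by a line bundle does not change its second Chern class. The proposition now follows from the Whitney formula applied to \eqref{eq:seq}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
The first inequality in \eqref{eq:main} is Lemma~\ref{lem:kappa2}. For the second one, put
$$e:=c_2\bigl(\Omega^1_S(\log A)\bigr)=c_2(S)+N\cdot A .$$
The residue at a node trivializes the dualizing sheaf up to sign, so $\omega\cdot Z_j=0$. Since $N$ is nef, \eqref{eq:delta} gives
$$\sum_j\frac1{m_j}\,Z_j\cdot(\omega+f^*N)\le\delta\cdot N .$$
Together with \eqref{eq:KX}, Proposition~\ref{prop:c2} and the projection formula, this yields
\begin{align*}
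c_2(X,D)\cdot(K_X+D)&\le\chi e+\kappa\cdot N+\chi N^2+\delta\cdot N,\\
(K_X+D)^3&=\omega^3+3\,\kappa\cdot N+3\chi N^2 .
\end{align*}
Theorem~\ref{thm:GT} applies by Lemma~\ref{lem:dlt}, and gives
$$3\omega^3+9\,\kappa\cdot N+9\chi N^2\le8\chi e+8\,\kappa\cdot N+8\chi N^2+8\,\delta\cdot N .$$
This is \eqref{eq:main}.

To obtain \eqref{eq:linear}, fix a very ample $A$ for which $N$ is nef, and a number $b>0$ such that $bH-N$ is nef. These choices do not depend on the family. By \eqref{eq:c0},
$$(8\delta-\kappa)\cdot N\le8c_0\,\kappa\cdot N\le8c_0b\;\kappa\cdot H .$$
The remaining term on the right hand side of \eqref{eq:main} depends only on $S$, $A$ and $\chi$. \qed

\section{Negativity of the discriminant and rigidity}\label{sec:rigid}

\subsection{The components of the discriminant}
Let $D$ be an irreducible curve of geometric genus $\gamma$ on a smooth surface $S$. If the normalization of $D$ is immersed in $S$, then $K_S\cdot D-(2\gamma-2)$ is the degree of its conormal bundle. For a component of a discriminant, this number admits the following lower bound, whatever the singularities of $D$ are.

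\begin{propo}[Negativity of the discriminant]\label{prop:neg}
Consider a stable family over a smooth projective surface $S$. Let $D$ be an irreducible component of $\delta$, of multiplicity $m$ and geometric genus $\gamma$. Then
$$\kappa\cdot D\le\chi^2\,m\,\bigl(K_S\cdot D-(2\gamma-2)\bigr).$$
\end{propo}

\begin{proof}
Let $\iota:\wt D\to S$ be the normalization of $D$, and put $\mathscr C:=\iota^*\omega_S\otimes\omega_{\wt D}^{-1}$. This line bundle has degree $K_S\cdot D-(2\gamma-2)$.

\medskip
\noindent\textbf{Step 1.} \emph{Splitting the fibres over $D$.}

Consider the gluing morphism attached to the dual graph of the general fibre over $D$. It is finite. So there is a finite morphism $\rho:T\to\wt D$ from a smooth connected projective curve, of degree $r$ say, such that the family over $T$ is obtained by gluing stable families $Y_v\to T$ along pairs of marked sections. Let $z_1,\dots,z_k$ be the resulting sections of nodes. Let $\mathscr L_j$ be the line bundle on $T$ given by the tensor product of the cotangent lines to the two branches at $z_j$.

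The dual graph is connected and has at least one edge. Hence every $Y_v$ has a marked section that is a branch of some $z_j$, and different $Y_v$ give different branches. We apply Lemma~\ref{lem:hodge}$(ii)$ to one such section for each $v$. Since $\chi_v\le\chi$ and all cotangent lines have non-negative degree, (F3) gives
\begin{equation}\label{eq:step1}
r\,\kappa\cdot D=\sum_v\deg\kappa_v\le\chi^2\sum_{j=1}^k\deg\mathscr L_j .
\end{equation}

\medskip
\noindent\textbf{Step 2.} \emph{The differential of the equation of a branch.}

Let $a\in\wt D$, and let $w$ be a reduced local equation of the analytic branch of $D$ that corresponds to $a$. Where $\iota$ is an immersion, the wedge product identifies $\mathscr C$ with the conormal bundle of $\iota$. Thus $dw$ defines a section of $\mathscr C$ on a punctured neighbourhood of $a$.

This section extends holomorphically across $a$. To see it, choose coordinates $(p,q)$ on $S$ such that $p$ is not constant on the branch, and a coordinate $\zeta$ on $\wt D$. Up to sign, the section is
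$$\frac{\partial w/\partial q}{dp/d\zeta}\;(dp\wedge dq)\otimes(d\zeta)^{-1}.$$
The form $dp/(\partial w/\partial q)$ generates the dualizing sheaf of the branch, and this sheaf contains the holomorphic form $d\zeta$. The coefficient above is the ratio of $d\zeta$ to this generator, so it is holomorphic.

\medskip
\noindent\textbf{Step 3.} \emph{The leading term of the smoothing parameter.}

\begin{claim}\label{claim:map}
There are positive integers $m_1,\dots,m_k$ with sum $m$ and non-zero morphisms $\mathscr L_j\to\rho^*\mathscr C^{\otimes m_j}$.
\end{claim}

\noindent\emph{Proof of Claim~\ref{claim:map}.}
Let $\tau\in T$, and let $w$ be an equation of the branch of $D$ that corresponds to $\rho(\tau)$. In the Kuranishi space of the fibre over $\tau$, let $t$ be an equation of the locus where the node $z_j(\tau)$ persists. By (F2), the conormal vector $dt$ defines a generator $[t]$ of $\mathscr L_j$ near $\tau$.

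Let $h$ be the pull-back of $t$ to the germ of $S$ at $\iota(\rho(\tau))$. It is not identically zero, because the general fibre of the family is smooth. It vanishes on the branch $\{w=0\}$, because the node persists along $T$. Write
$$h=w^{m_j}h_1,$$
where $m_j\ge1$ and $h_1$ is holomorphic and not divisible by $w$. The integer $m_j$ is a locally constant function of $\tau$, hence is constant. Taking $\tau$ general and using (F2), we find $\sum_jm_j=m$.

Near $\tau$, define a morphism by
$$[t]\longmapsto h_1|_T\cdot(\rho^*dw)^{\otimes m_j}.$$
It is holomorphic by Step 2, and it is not zero. The right hand side is unchanged if $w$ is multiplied by a unit. If $t$ is multiplied by a unit, both sides are multiplied by the restriction of that unit to $T$. So these local morphisms glue, and the claim is proved.

\medskip
The claim gives $\deg\mathscr L_j\le r\,m_j\deg\mathscr C$. Summing over $j$ and using \eqref{eq:step1} finishes the proof of the proposition.
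\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
Write $\varphi_t$ for the moduli map of the slice over $t$. The numerical class $\kappa$ of a slice does not depend on $t$, and $\nu(\kappa)\ge2$. A general complete intersection surface $S\subset B$ of very ample divisors is not contained in the discriminant of the slice over $t_0$, and it satisfies $(\kappa|_S)^2>0$. Such surfaces cover a dense subset of $B$. So we may assume that $B=S$ is a surface and that $\kappa$ is nef and big.

It is enough to prove the statement over a dense open subset of $T$. We may thus assume that the support $\Delta\subset S\times T$ of the discriminant contains no slice $S\times\{t\}$.

\medskip
\noindent\textbf{Step 1.} \emph{The discriminant does not move.}

Suppose that an irreducible component of $\Delta$ dominates $S$. It also dominates $T$. Let $\overline T$ be the smooth compactification of $T$, and let $W$ be a resolution of the closure of this component in $S\times\overline T$. The projection $\pi:W\to S$ is generically finite, so $K_W=\pi^*K_S+R$ with $R$ effective.

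Let $t\in T$ be general, and let $\wt D$ be a connected component of the fibre of $W\to\overline T$ over $t$. It is a smooth curve, of genus $\gamma$ say, and $\pi$ maps it birationally onto a component $D$ of the discriminant of the slice over $t$. The curve $\wt D$ is nef on $W$ and $\wt D^2=0$. Hence
$$2\gamma-2=K_W\cdot\wt D\ge K_S\cdot D .$$
Proposition~\ref{prop:neg} then gives $\kappa\cdot D\le0$. On the other hand, $\pi^*\kappa$ is big and $\wt D$ is a non-zero nef class, so $\kappa\cdot D=\pi^*\kappa\cdot\wt D>0$. This is a contradiction. Therefore $\Delta=D_0\times T$ for a reduced, possibly empty, curve $D_0\subset S$.

\medskip
\noindent\textbf{Step 2.} \emph{Restriction to curves.}

Let $\Gamma\subset S$ be a smooth irreducible ample curve that is not contained in $D_0$. For every $t$ we get a family of smooth pointed curves over the fixed curve $\Gamma\setminus D_0$. It is non-isotrivial because $\kappa\cdot\Gamma>0$. By Theorem~\ref{thm:PA}, there are only finitely many maps $\varphi_t|_\Gamma$. Since $T$ is connected, they all coincide. The curves $\Gamma$ cover a dense subset of $S$, so $\varphi_t$ does not depend on $t$. \qed

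\begin{coro}\label{cor:bounded}
Let $B$ be a smooth projective variety of dimension $d$, let $H$ be an ample divisor and let $h>0$. Only finitely many stable families over $B$ of variation at least two satisfy $\kappa\cdot H^{d-1}\le h$.
\end{coro}

\begin{proof}
The classes $\kappa$ lie in a fixed lattice of $N^1(B)_\R$, and the nef classes of degree at most $h$ form a compact set. So only finitely many classes $\kappa$ occur. The graphs of the moduli maps then have finitely many Hilbert polynomials, and these maps lie in an open subscheme of finite type of $\Hom(B,\Mb_{g,n})$.

Having smooth general fibre and having variation at least two are open conditions. By Theorem~\ref{thm:Olsson}, our families are therefore the points of a stack of finite type. If they had infinitely many moduli maps, some smooth connected curve $T$ would map to this stack with non-constant image in $\Hom(B,\Mb_{g,n})$. This contradicts Theorem~\ref{thm:D}. We conclude with Lemma~\ref{lem:twists}.
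\end{proof}

\section{Finiteness of stable families}\label{sec:finite}

\subsection{Families whose class approaches a fibre class}
Inequality \eqref{eq:linear} allows $\kappa$ to go to infinity along a ray of square zero. The next proposition rules this out for the ray of a fibration.

\begin{propo}\label{prop:fibre}
Let $S$ be a smooth projective surface with a fibration onto a curve, let $F$ be the class of a fibre, let $H$ be ample and let $M>0$. Consider a sequence of stable families over $S$, with classes $\kappa_i$, and a sequence of real numbers $a_i>0$. Assume that for all $i$
$$\kappa_i^2>0,\qquad \kappa_i-a_iF\ \text{ is nef},\qquad \kappa_i\cdot F\le M,\qquad \kappa_i\cdot H\le Ma_i .$$
Then the sequence $(a_i)$ is bounded.
\end{propo}

\begin{proof}
Let $\delta_i$ and $\varphi_i$ be the discriminant and the moduli map of the $i$-th family. We split the sequence in two and treat the two parts separately.

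\medskip
\noindent\textbf{Case 1.} \emph{Each $\delta_i$ has a component $D_i$ with $F\cdot D_i>0$.}

Let $m_i$ be the multiplicity of $D_i$ in $\delta_i$, and $\gamma_i$ its geometric genus. By \eqref{eq:c0},
\begin{equation}\label{eq:degrees}
m_i\,F\cdot D_i\le F\cdot\delta_i\le c_0M,\qquad H\cdot D_i\le H\cdot\delta_i\le c_0Ma_i .
\end{equation}
Since $\kappa_i-a_iF$ is nef, we have $\kappa_i\cdot D_i\ge a_i$. As $m_i\le c_0M$, Proposition~\ref{prop:neg} gives
\begin{equation}\label{eq:lower}
K_S\cdot D_i-(2\gamma_i-2)\ge\eta\,a_i,\qquad\text{where }\eta:=\frac1{\chi^2c_0M}.
\end{equation}
Fix $b>0$ such that $bH-K_S$ is nef. By \eqref{eq:lower} and \eqref{eq:degrees},
$$2\gamma_i-2\le K_S\cdot D_i\le b\,c_0Ma_i .$$
Now apply Theorem~\ref{thm:MY1eps} with $\ep:=\eta/(2bc_0M)$. We obtain
$$\eta\,a_i\le K_S\cdot D_i-(2\gamma_i-2)\le\ep\,(2\gamma_i-2)+C_\ep\,F\cdot D_i\le\frac\eta2\,a_i+C_\ep\,c_0M .$$
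Hence $a_i\le2C_\ep c_0M/\eta$.

\medskip
\noindent\textbf{Case 2.} \emph{Each $\delta_i$ is contained in a union of fibres.}

There are only countably many indices. So a very general fibre $F_0$ is smooth, is disjoint from all the $\delta_i$, and satisfies $\varphi_i|_{F_0}\ne\varphi_j|_{F_0}$ whenever $\varphi_i\ne\varphi_j$. Each family restricts to a family of smooth pointed curves over $F_0$. This restriction is non-isotrivial, because $\kappa_i^2>0$ forces $\kappa_i\cdot F>0$ by the Hodge index theorem. By Theorem~\ref{thm:PA}, only finitely many maps $\varphi_i$ occur. Thus $\kappa_i\cdot H$ is bounded, and so is $a_i\le(\kappa_i\cdot H)/(F\cdot H)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $B'\to B$ be a resolution. The pull-back of an admissible cone is admissible. By Lemma~\ref{lem:twists}, non-isomorphic stable families over $B$ have non-isomorphic pull-backs to $B'$. So we may assume that $B$ is smooth, of dimension $d\ge2$. Write $\Pi=\Pi_0+\sum_j\R_{\ge0}F_j$ as in the introduction, and let $H$ be very ample.

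Suppose that there is an infinite sequence of pairwise non-isomorphic stable families of variation at least two, with classes $\kappa_i\in\Pi$. By Corollary~\ref{cor:bounded},
$$h_i:=\kappa_i\cdot H^{d-1}\longrightarrow\infty .$$

\medskip
\noindent\textbf{Step 1.} \emph{Restriction to a surface.}

Let $S$ be the intersection of $d-2$ very general members of $|H|$. It is contained in none of the countably many discriminants, so each family restricts to a stable family over $S$. From now on all intersection numbers are computed on $S$. We have $\kappa_i\cdot H=h_i$, and $\kappa_i^2>0$ because $\nu(\kappa_i)\ge2$. By Theorem~\ref{thm:C},
\begin{equation}\label{eq:growth}
\kappa_i^2\le C\,(h_i+1)
\end{equation}
with $C$ independent of $i$.

\medskip
\noindent\textbf{Step 2.} \emph{The classes $\kappa_i$ have a large fibre component.}

Write $\kappa_i=R_i+\sum_ja_{ij}F_j$ with $R_i\in\Pi_0$ and $a_{ij}\ge0$. The function $R\mapsto R^2$ is positive on the compact set $\{R\in\Pi_0: R\cdot H=1\}$. So there is $c>0$ such that $R^2\ge c\,(R\cdot H)^2$ for all $R\in\Pi_0$. As all the classes involved are nef, \eqref{eq:growth} gives
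$$c\,(R_i\cdot H)^2\le R_i^2\le\kappa_i^2\le C\,(h_i+1).$$
Thus $R_i\cdot H=O(\sqrt{h_i})$, and $\sum_ja_{ij}\,F_j\cdot H\ge h_i/2$ for $i$ large. If $\Pi=\Pi_0$, this is already a contradiction. Otherwise, after passing to a subsequence, there are an index $j$ and a constant $c'>0$ such that $a_{ij}\ge c'h_i$ for all $i$.

\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.}

The divisor $F_j|_S$ is semiample of numerical dimension one. Its class is therefore a positive multiple of the class $F$ of a fibre of a fibration of $S$ onto a curve. Define $a_i$ by $a_iF\equiv a_{ij}F_j|_S$. Then $\kappa_i-a_iF$ is nef on $S$, and $h_i/a_i$ is bounded. In particular $a_i\to\infty$. Moreover
$$a_i\,\kappa_i\cdot F\le\kappa_i^2\le C\,(h_i+1),$$
so $\kappa_i\cdot F$ is bounded. By Proposition~\ref{prop:fibre} the sequence $(a_i)$ is bounded, a contradiction. \qed

\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:app}}

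\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $B$ has Picard number one, every non-zero nef class is ample. So the nef cone is admissible, and every non-isotrivial stable family has variation $\dim B\ge2$. If $B$ is a Mori dream space, its nef cone is spanned by finitely many semiample divisors \cite[Definition 1.10]{HK00}, and is again admissible. Fano manifolds are Mori dream spaces by \cite[Corollary 1.3.2]{BCHM10}. In both cases we apply Theorem~\ref{thm:B} to the whole nef cone.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
$(i)$ Take $A=0$ in Theorem~\ref{thm:C}. Since $N=0$ and $c_2(S)=24$, we get $\omega^3\le64\chi$ and $\kappa^2\le64\chi^2(\chi+2)$. By Sterk's theorem \cite{Ste85}, there is a cone $\Pi$ spanned by finitely many nef divisors whose translates under $\Aut(S)$ contain every nef and big class. Nef divisors on a K3 surface are semiample, so $\Pi$ is admissible. Now apply Theorem~\ref{thm:B}.

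$(ii)$ Let a connected algebraic group $G$ act transitively on $B$, and suppose that $B$ carries a stable family of variation at least two, with moduli map $\varphi$. Any element of $G$ can be joined to the identity by a morphism $T\to G$ from a smooth connected curve. Pull the family back by the action map $B\times T\to B$. Theorem~\ref{thm:D} shows that $\varphi$ is $G$-invariant, hence constant, which is absurd. Finally, a morphism from $\PP^d$ whose image has dimension less than $d$ is constant.
\end{proof}

\subsection{About the assumptions}\label{ss:assumptions}
Stable families of large variation are plentiful, since every subvariety of $\Mb_{g,n}$ that meets $M_{g,n}$ has a finite cover carrying one. The quintic del Pezzo surface $\Mb_{0,5}$ is an example for Theorem~\ref{thm:A}$(ii)$. The Godeaux--Serre construction gives examples for Theorem~\ref{thm:A}$(i)$.

\begin{example}[A base of Picard number one]
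The curves $y^5=P(x)$ with $\deg P=5$, and their admissible degenerations, define a finite morphism $\Mb_{0,5}/\mathfrak S_5\to\Mb_6$. The class group of its source has rank one. Take a Galois level cover of $\Mb_6$ that carries an equivariant family \cite{Loo94}. Let $Y$ be the normalization of a component of the preimage of our surface, and let $G$ be the stabilizer of this component. Then $\Cl(Y)_\Q^G$ has dimension one.

Choose an equivariant, projectively normal embedding $Y\subset\PP(W)$. Let $Y'\subset\PP(W\oplus V)$ be the cone over $Y$ with vertex $\PP(V)$, where $V$ is a sum of many copies of the regular representation of $G$. The vertex and the locus where $G$ does not act freely have codimension at least three in $Y'$. Moreover $\Cl(Y'/G)_\Q=\Cl(Y)_\Q^G$. A very general complete intersection surface $B\subset Y'/G$ of large degree avoids the images of both loci. It is normal and has Picard number one by \cite{RS06,RS09}. Its preimage in $Y'$ is finite over $Y$, and $G$ acts freely on it. So the family descends to a stable family of genus $6$ and variation two over $B$.
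\end{example}

The next example shows that Theorem~\ref{thm:B} fails in general if $\Pi$ is replaced by the whole nef cone.

\begin{example}[A K3 surface with infinitely many families]\label{ex:K3}
The boundary of $\Mb_{0,5}$ consists of the ten lines of this del Pezzo surface. It belongs to $|-2K|$ and has fifteen nodes. Let $S$ be the minimal resolution of the double cover branched along it, and let $q:S\to\Mb_{0,5}$ be the natural morphism. Then $S$ is a K3 surface of Picard number $5+15=20$. Hence $\Aut(S)$ is infinite, by a theorem of Shioda and Inose \cite{SI77}. Since $q$ has degree two, the morphisms $q\circ\sigma$ with $\sigma\in\Aut(S)$ give infinitely many stable families of variation two.
\end{example}

\begin{remark}
The other hypotheses are necessary as well.
\begin{enumerate}
\item[$\ast$] \emph{Variation at least two.} Compose a projection $\PP^1\times\PP^1\to\PP^1$ with the self-maps of $\PP^1=\Mb_{0,4}$. This gives infinitely many stable families of variation one.
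\item[$\ast$] \emph{Smooth general fibre.} The boundary of $\Mb_{0,6}$ contains $\Mb_{0,4}\times\Mb_{0,4}=\PP^1\times\PP^1$, which has finite self-maps of arbitrarily large degree.
\item[$\ast$] \emph{Fibres of dimension one.} The members of a general net of quintic surfaces in $\PP^3$ have at worst Du Val singularities. They form a family of canonical surfaces of variation two over $\PP^2$, and this family can be pulled back by the endomorphisms of $\PP^2$.
\end{enumerate}
\end{remark}

In Example~\ref{ex:K3} the number $\kappa^2$ is the same for all the families. We do not know whether $\kappa^2$ is bounded over every fixed surface. Our argument gives only \eqref{eq:linear} when the classes $\kappa$ leave every admissible cone, for instance when they approach an irrational nef ray of square zero.

\end{document}
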